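\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathsf V}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dt}{\partial_t}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
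\newcommand{\ff}{\mathfrak f}
\newcommand{\cc}{\mathfrak c}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pp}{\mathfrak p}
\newcommand{\uM}{\underline M}
\newcommand{\LL}{\mathbf L}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \textbf{#1}}

\begin{document}

\title[Critical time for the hyperbolic sine-Gordon equation]
{On the critical time for the two-dimensional hyperbolic stochastic sine-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh, Robert, Sosoe, and Wang constructed solutions to the renormalized hyperbolic stochastic sine-Gordon equation on $\T^2$ up to a small random time, and suggested $16\pi/\be^2$ as the critical time. For smooth data and any $\tau<12\pi$, we construct the solution on $[0,\tau/\be^2]$, with probability tending to one as $|\be|\to\infty$ or as the coupling constant tends to zero. The constant $12\pi$ is optimal, in the sense that the nonlinear part of the solution loses all positive Sobolev regularity at time $12\pi/\be^2$. We also prove almost sure local well-posedness of the damped model with free field data, for every coupling constant and all $\be^2<6\pi$.
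\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic sine-Gordon equation}

This paper concerns the lifespan of solutions to the following equation on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{SSG}
\dt^2u+(1-\Delta)u+\gamma\sin(\be u)=\xi,\qquad (u,\dt u)|_{t=0}=(u_0,u_1).
\end{equation}
Here $\be,\gamma\in\R\setminus\{0\}$ and $\xi$ is a space-time white noise.

The noise makes $u$ a distribution, so the nonlinearity has to be renormalized. Oh, Robert, Sosoe, and Wang \cite{ORSW1} did this with a time-dependent constant, following the treatment of polynomial nonlinearities in \cite{GKO}. They proved that the regularized solutions converge up to a small random time, for every $\be$ and all data in $H^s\times H^{s-1}$, $s>0$. Since there is no damping, the solution heats up: at time $t$ the problem is as singular as the equilibrium problem with $\be^2t/2$ in place of $\be^2$. The parabolic model is locally well-posed for $\be^2<8\pi$, by the works of Hairer--Shen \cite{HS} and Chandra--Hairer--Shen \cite{CHS}. By analogy, it was suggested in \cite{ORSW1} that new renormalizations appear at the times
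\[
T_j=\frac{16j\pi}{(j+1)\be^2},\qquad j\ge1,
\]
and that their limit $16\pi/\be^2$ is critical.

Later work has concentrated on the damped equation
\begin{equation}\label{SdSG}
\dt^2u+\dt u+(1-\Delta)u+\gamma\sin(\be u)=\sqrt2\,\xi .
\end{equation}
Its invariant Gibbs dynamics was constructed for $\be^2<2\pi$ in \cite{ORSW2}, and pathwise global well-posedness in the same range was proved in \cite{GHOZ}. Zine \cite{Zine} extended the Gibbs dynamics to $\be^2<2\pi\big(1+\frac{3\sqrt{241}-41}{122}\big)\approx2.046\pi$. He also identified $\be^2=6\pi$ as a critical value, at which the imaginary Gaussian multiplicative chaos diverges. For \eqref{SSG}, the values $2.046\pi$ and $6\pi$ correspond to $\be^2t\approx4.09\pi$ and $\be^2t=12\pi$. Our aim is to construct solutions in the whole range below the latter value.

\subsection{The renormalized equation}

Fix an even, non-negative $\chi\in C_c^\infty(\R^2)$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Let $\mathbf P_N$ be the Fourier multiplier with symbol $\chi(\cdot/N)$. Let $\Psi$ solve $\dt^2\Psi+(1-\Delta)\Psi=\xi$ with zero data, and set $\Psi_N=\mathbf P_N\Psi$ and $\sigma_N(t)=\E[\Psi_N(t,x)^2]$. Almost surely, $\Psi_N\to\Psi$ in $C([0,T];H^{-\varepsilon}(\T^2))$ for all $T,\varepsilon>0$; see \cite{GKO,ORSW1}. The renormalized equation is
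\begin{equation}\label{RSSG}
\begin{cases}
\dt^2u_N+(1-\Delta)u_N+\gamma e^{\frac{\be^2}2\sigma_N(t)}\sin(\be u_N)=\mathbf P_N\xi,\\
(u_N,\dt u_N)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
It has a unique global solution for each $N$. The equation of \cite[Theorem 1.2]{ORSW1} is the case $\gamma=1$, and the limit obtained there belongs to $\Psi+C([0,T];H^\sigma(\T^2))$ for some $\sigma>0$.

\subsection{Main results}

We consider two asymptotic regimes, each with a small parameter $\varpi$:
\begin{enumerate}
\item[(a)] $\be$ is fixed and $\varpi=|\gamma|\to0$;
\item[(b)] $\gamma$ is fixed, for instance $\gamma=1$, and $\varpi=|\be|^{-1}\to0$.
\end{enumerate}

\begin{theorem}\label{THM:main}
Let $0<\tau<12\pi$, let $T=\tau/\be^2$, and let $u_0,u_1\in C^\infty(\T^2)$. In each of the regimes \textup{(a)} and \textup{(b)}, there is an event $\Omega_*$, with $\PP(\Omega_*^c)=O(\varpi^A)$ for every $A>0$, on which the following holds almost surely.
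\begin{enumerate}
\item[\textup{(i)}] The sequence $u_N-\Psi_N$ converges in $C^s([0,T]\times\T^2)$ for some $s=s(\tau)>0$. In particular, $u_N$ converges to a limit $u$ in $C([0,T];H^{-\varepsilon}(\T^2))$ for every $\varepsilon>0$.
\item[\textup{(ii)}] If $\tau\ge10\pi$, then $u(T)-\Psi(T)\notin H^\sigma(\T^2)$ for every $\sigma>\frac{12\pi-\tau}{8\pi}$.
\end{enumerate}
\end{theorem}

Thus the solution passes $T_1=8\pi/\be^2$ and $T_2=32\pi/(3\be^2)$ with no further renormalization. Part (ii), applied with $\tau$ close to $12\pi$, shows that the range in part (i) cannot be enlarged.

\begin{corollary}\label{COR}
Let $\tau\ge12\pi$, $T=\tau/\be^2$, $\sigma,\varepsilon>0$, and $u_0,u_1\in C^\infty(\T^2)$. In each regime, any event on which $u_N$ converges in probability in $C([0,T];H^{-\varepsilon})$ to an element of $\Psi+C([0,T];H^\sigma)$ has probability $O(\varpi^A)$ for every $A>0$.
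\end{corollary}

Corollary \ref{COR} concerns the solution itself. The divergence of a Picard iterate gives only a milder form of ill-posedness; see \cite{OT}.

Our proof also applies to \eqref{SdSG}, with a short time in place of a small coupling. Let $\Psi^{\rm d}$ be the stationary solution to \eqref{SdSG} with $\gamma=0$. The law of $(\Psi^{\rm d},\dt\Psi^{\rm d})(0)$ is the product of the massive Gaussian free field and the white noise. Set $\Psi_N^{\rm d}=\mathbf P_N\Psi^{\rm d}$ and $\sigma_N^{\rm d}=\E[\Psi_N^{\rm d}(t,x)^2]$.

\begin{theorem}\label{THM:damped}
Let $0<\be^2<6\pi$, $\gamma\in\R$, and $u_0,u_1\in C^\infty(\T^2)$. Let $u_N$ solve
\[
\dt^2u_N+\dt u_N+(1-\Delta)u_N+\gamma e^{\frac{\be^2}2\sigma_N^{\rm d}}\sin(\be u_N)=\sqrt2\,\mathbf P_N\xi
\]
with data $(\Psi_N^{\rm d},\dt\Psi_N^{\rm d})(0)+(u_0,u_1)$. There are $s=s(\be)>0$ and an almost surely positive random time $T$ such that $u_N-\Psi_N^{\rm d}$ converges almost surely in $C^s([0,T]\times\T^2)$.
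\end{theorem}

The proof has two parts. The first is a bound on the Picard iterates of every order (Proposition \ref{PROP:diag}). It uses Hepp's sectors \cite{Hepp} and the charge cancellations known from the Coulomb gas and the parabolic model \cite{Fro,HS,CHS}. We keep time on the physical side and take absolute values only after a spatial Fourier transform. The light cone then plays no part in the power counting, and a single type of divergence remains. It is removed by the oddness of the sine.

The second part passes from the iterates to the solution (Proposition \ref{PROP:step}). As in Bringmann \cite{Bri} and Deng--Nahmod--Yue \cite{DNY}, we induct on frequencies and use the independence of the high modes from the low ones. As in Deng--Hani \cite{DH}, we construct an approximate solution together with a parametrix for the linearized equation. The difficulty is that conditioning on the frequencies below $M$ costs a large power of $M$ at each order, while the frequencies just above $M$ gain only a small power. We therefore give each dyadic scale its own complex coupling constant, condition at many different scales, and take the geometric mean of the resulting bounds. This is the logarithmic convexity of the domain of convergence of a power series. It makes the loss as small as we wish, and no random tensor estimates are needed.

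\begin{remark}
We do not prove that the solution reaches the time $12\pi/\be^2$ almost surely for fixed $\be$ and $\gamma$. Nor do we exclude a limit of a different kind after that time. Unlike \cite{ORSW1}, we take the deterministic data to be smooth. Theorem \ref{THM:damped} is local in time and regularizes the noise, whereas \cite{ORSW2,Zine} truncate the nonlinearity and obtain global dynamics in their smaller ranges.
\end{remark}

\noindent\textbf{Notations.}
Let $\T^2_\Ld=(\R/2\pi\Ld\Z)^2$ for $\Ld\ge1$. We write $z=(t,x)$, and $|z-z'|$ for the distance in $\R\times\T^2_\Ld$. We set $\int d\zeta=(2\pi\Ld)^{-2}\sum_{\zeta\in\Ld^{-1}\Z^2}$, so that $F(x)=\int\ft F(\zeta)e^{\ii\zeta\cdot x}d\zeta$. From now on, $K,L,M,N,Q,R$ are dyadic numbers $\ge1$. We fix a smooth radial Littlewood--Paley partition $1=\sum_K\varphi_K$, with $\varphi_K$ supported in $\{K/2\le|\zeta|\le2K\}$, or in $\{|\zeta|\le2\}$ if $K=1$. The associated projections are $\Pi_K$. We write $\mathcal C^s=B^s_{\infty,\infty}(\T^2_\Ld)$. A norm without a subscript is the space-time supremum norm or the corresponding operator norm.

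\section{On multilinear functionals of the imaginary chaos}

\subsection{Preliminary results}

We first put our three problems in one form. Let $u^{\rm lin}$ be the linear solution with data $(u_0,u_1)$. Subtract $u^{\rm lin}$ and the stochastic convolution from the solution, multiply by $\be$, and dilate space-time by $\Ld$. The equation becomes
\begin{equation}\label{v}
v=\I[f_m(v)],\qquad f_m(z,y)=-g\,e^{\frac12\E[\Phi_m(z)^2]}\sin\big(\Phi_m(z)+\phi(z)+y\big)
\end{equation}
on $[0,T]\times\T^2_\Ld$. Here $\phi(z)=\be u^{\rm lin}(z/\Ld)$, $\Phi(z)=\be\Psi(z/\Ld)$ (or $\be\Psi^{\rm d}(z)$), and $\Phi_m$ is the image of $\Phi$ under the Fourier multiplier $m$. The Duhamel operator $\I$ has the kernel $S(z-z')$, where
\[
\ft S(t,\zeta)=\ind_{t>0}\,e^{-\nu t/2}\,\omega^{-1}\sin(t\omega),\qquad\omega=(\mathsf m^2+|\zeta|^2)^{1/2}.
\]
The parameters, and a function $\vartheta$ used below, are as follows. Row (c) is the setting of Theorem \ref{THM:damped}.
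\[
\begin{array}{c|cccccc}
&\Ld&g&T&\nu&\mathsf m&\vartheta(t,t')\\ \hline
\text{(a)}&1&\be\gamma&\tau/\be^2&0&1&\frac12\be^2\min(t,t')\\
\text{(b)}&\be^2&\be^{-3}\gamma&\tau&0&\be^{-2}&\frac12\min(t,t')\\
\text{(c)}&1&\be\gamma&1&1&\sqrt3/2&\be^2e^{-|t-t'|/2}
\end{array}
\]
Set $\al(t)=\vartheta(t,t)/(4\pi)$. Our hypotheses say that $\max_{[0,T]}\al(t)<\frac32$. Define
\[
\dl=\min\Big(\tfrac14,\ \tfrac32-\max_{[0,T]}\al(t)\Big),\qquad\al=\tfrac32-\dl .
\]
We work on $[0,T_0]$ with $T_0\le T$. The coupling $g$ and the derivatives of $\phi$ stay bounded in each case. Until Subsection \ref{SUBSEC:sharp}, constants are independent of $\Ld$, $g$, $T_0$, and all dyadic parameters.

The kernel $S$ is the periodization of
\[
\ind_{|x|<t}\,\frac{e^{-\nu t/2}}{2\pi}\,\frac{\cos(\mathsf m\sqrt{t^2-|x|^2})}{\sqrt{t^2-|x|^2}} .
\]
Hence, for bounded times,
\begin{equation}\label{S}
\begin{gathered}
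\jb\zeta|\ft S|+|\dt\ft S|\les1,\qquad\|S(t)\|_{L^1}\le|t|,\\
\|S(t+t',\cdot+x')-S(t)\|_{L^1}\les|(t',x')|^{1/2}.
\end{gathered}
\end{equation}
In particular, $\|\I\|\le T_0^2/2$, and $\I$ maps $L^\infty$ to $C^{1/2}_{t,x}$ and $L^\infty_t\mathcal C^s$ to $L^\infty_t\mathcal C^{s+1/2}$.

Write $\E[\Phi(z)\Phi(z')]=\int\ft\Gamma(t,t',\zeta)e^{\ii\zeta\cdot(x-x')}d\zeta$. In cases (a) and (b), and in case (c), the symbol $\ft\Gamma$ equals respectively
\[
\frac{\be^2}{\Ld}\int_0^{\min(t,t')}\ft S(t-r,\zeta)\ft S(t'-r,\zeta)\,dr,
\qquad
\frac{\vartheta(t,t')}{\jb\zeta^2}\Big(\cos\omega(t-t')+\frac{\sin\omega|t-t'|}{2\omega}\Big).
\]
It follows that, for $j,j'\in\{0,1\}$,
\begin{equation}\label{Gamma}
|\dt^j\partial_{t'}^{j'}\ft\Gamma|\les\jb\zeta^{j+j'-2},\qquad
\ft\Gamma=\vartheta(t,t')\frac{\cos((t-t')|\zeta|)}{\jb\zeta^2}+O(\jb\zeta^{-3}).
\end{equation}

A \emph{cutoff of scale $L$} is one of the multipliers $\ind_{|\zeta|\le L}$, $\ind_{|\zeta|\le2L}$, or $\chi(\zeta/r)$ with $2L\le r<4L$. It equals $1$ for $|\zeta|\le L$ and vanishes for $|\zeta|\ge4L$. By \eqref{Gamma}, $e^{\frac12\E[\Phi_m(z)^2]}\sim L^{\al(t)}$ for such a cutoff $m$. When $m=\ind_{|\zeta|\le L}$, we write $\Phi_L$ and $f_L$, and we let $\F_L$ be the $\sigma$-algebra generated by $\Phi_L$. If $m$ has scale at least $M$, then $\Phi_m-\Phi_M$ is independent of $\F_M$.

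\begin{lemma}\label{LEM:cov}
Let $m,m'$ be cutoffs of scales $L,L'\ge M$, and set
\[
\Gamma_K(z,z')=\int_{|\zeta|>M}\varphi_K(\zeta)m(\zeta)m'(\zeta)\ft\Gamma(t,t',\zeta)e^{\ii\zeta\cdot(x-x')}d\zeta .
\]
With $r=\min(1,|z-z'|)$, we have $|\Gamma_K(z,z')|\les\jb{Kr}^{-1/12}$ and
\[
\sum_{K\le K'}\Gamma_K(z,z')=2\al(t)\log_+\frac{\min(K',r^{-1},L,L')}M+O(1).
\]
\end{lemma}

\begin{proof}
Clearly $|\Gamma_K|\les1$, so let $Kr\gg1$. The error term in \eqref{Gamma} contributes $O(K^{-1})$. Smoothing the sharp cutoffs over a width $K(Kr)^{-1/12}\ge1$ changes $\Gamma_K$ by $O((Kr)^{-1/12})$. For $h$ supported in a fixed annulus, stationary phase gives
\[
\Big|\int_{\R^2}h(y)e^{\ii(t|y|+x\cdot y)}dy\Big|\les\|h\|_{C^5}\jb{(t,x)}^{-1/2},
\]
and the last factor can be replaced by $\jb x^{-3}$ if $|x|\ge2|t|$. By rescaling and Poisson summation, the smoothed main term is $O((Kr)^{5/12-1/2})$. This proves the first bound, which shows that the terms with $Kr\ge1$ sum to $O(1)$. For the other terms, $\Gamma_K(z,z')=\Gamma_K(z,z)+O(Kr)$, and we conclude by \eqref{Gamma}.
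\end{proof}

For functions on a power of $\T^2_\Ld$, write $F\preceq G$ if $|\ft F|\les\ft G$. This relation is preserved under products. Let $\|F\|_W$ be the sum of the moduli of the coefficients of $F$ in the characters $e^{\ii\zeta\cdot x}$. This is an algebra norm. For functions supported in a ball of radius $O(1)$, it is controlled by the $C^2$-norm on $\T^2_\Ld$ and by the $C^3$-norm on $(\T^2_\Ld)^2$.

Let $p_K$ be the periodization of $e^{-K|x|}$. Then $0\le p_K\les1$ and $\ft p_K(\zeta)=2\pi K^{-2}\jb{\zeta/K}^{-3}$. We have $F\preceq p_K$ if $|\ft F|\les K^{-2}\ind_{|\zeta|\le2K}$. The same holds if $F$ is supported in a ball of radius $O(K^{-1})$ and $|\nabla^jF|\les K^j$ for $j\le3$.

\begin{lemma}\label{LEM:graph}
Consider a connected multigraph on a finite set $\V$, whose lines $\ell=\{i,j\}$ carry dyadic labels $K_\ell$. Let $\mathsf n(K)$ be the number of components of the subgraph on $\V$ formed by the lines with $K_\ell\ge K$, and set $\mathsf D=\prod_{K\ge2}2^{-(|\V|-\mathsf n(K))}$.
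\begin{enumerate}
\item[\textup{(i)}] If $F\preceq G$ and $|G|\les\prod_\ell p_{K_\ell}(x_i-x_j)$, then $|\int\mathsf AF\,dx|\les\Ld^2\mathsf D^2\|\mathsf A\|_W$ for every $\mathsf A$.
\item[\textup{(ii)}] With one time fixed, the set where $|t_i-t_j|\les K_\ell^{-1}$ for all $\ell$ has measure $O(\mathsf D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Build a spanning tree by adding lines in decreasing order of their labels. It has $|\V|-\mathsf n(K)$ lines with label at least $K$, so the product of its labels is $\mathsf D^{-1}$. Integration along this tree gives (ii) and $\|G\|_{L^1}\les\Ld^2\mathsf D^2$. Finally, $|\int\mathsf AF\,dx|\le\|\mathsf A\|_W\sup|\ft F|\les\|\mathsf A\|_W\|G\|_{L^1}$.
\end{proof}

\subsection{Estimates on the diagrams}

Fix $M\le N$ with $N\ge2$. For $q=\pm1$ and a cutoff $m$ of scale at least $M$, define the imaginary chaos
\[
\Theta^q_m=e^{\frac12\E[(\Phi_m-\Phi_M)^2]}e^{\ii q(\Phi_m-\Phi_M)}.
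\]
The moments of the Picard iterates will be sums of the following integrals.

A \emph{diagram} has a finite vertex set $\V$ with a root $0$. The other vertices are divided into \emph{families}. A non-empty set $\V_c\subset\V\setminus\{0\}$ of vertices is \emph{charged}, and the remaining vertices are \emph{smooth}. Each $i\in\V_c$ carries a charge $q_i=\pm1$, a scale $L_i\in[M,N]$, and two cutoffs $m_i^0=\ind_{|\zeta|\le L_i}$ and $m_i^1$ of that scale. It also carries two functions $h_i^\pm(z)$, which depend only on its family. Each $i\in\V$ carries a factor $S_i$ of one of three types:
\begin{equation}\label{types}
1,\qquad S(z_j-z_i)\ \text{ for a given smooth }j\ne i,\qquad\sum_jq_jS(z_j-z_i).
\end{equation}
The last sum is over the charged $j\neq i$ in the family of $i$, and $S_0=1$. Finally, there is a function $\mathsf A$ of the positions of the smooth vertices. We assume that $\mathsf A$ and $h_i^\pm$ are deterministic, that they vanish unless all spatial variables lie in a common ball of radius $O(1)$, and that at all times
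\begin{equation}\label{coef}
\|\mathsf A\|_W\le1,\qquad\|h_i^\pm\|_W+\|\nabla_{t,x}h_i^\pm\|_W\le1 .
\end{equation}
For a fixed root time $t_0$, the value of the diagram is
\[
\mathcal J=\sum_q\int\mathsf A\prod_{i\in\V}S_i\ \E\Big[\prod_{i\in\V_c}h_i^{q_i}(z_i)\big(\Theta^{q_i}_{m_i^1}-\Theta^{q_i}_{m_i^0}\big)(z_i)\Big]\,dx_0\prod_{i\ne0}dz_i .
\]

\begin{proposition}\label{PROP:diag}
Let $\kk>0$ and $K_*=\max_iL_i$. For every $R\le K_*$,
\begin{equation}\label{diag}
|\mathcal J|\les_{\kk,|\V|}\Ld^2N^\kk\Big(\frac R{K_*}\Big)^{2\dl}\prod_{i\in\V_c}\min(L_i,R)^{-2\dl/3}.
\end{equation}
If $S$ is replaced by $\Pi_{K_0}S$, $K_0\le N$, in one or more factors of the second type, then \eqref{diag} holds with $K_*=\max(K_0,\max_iL_i)$.
\end{proposition}

\begin{proof}
Choose $Q\gg1$ with $Q\sim N^{\kk'}$, where $\kk'>0$ is small in terms of $\kk$ and $|\V|$. In this proof, $C$ denotes exponents that depend only on $|\V|$.

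\step{Step 1: Sectors and dipoles.}
On the relevant bounded region, write $1=\sum_{K\le N}\psi_K(z)$. Here $\psi_K$ is smooth at scale $K^{-1}$ and supported in $|z|\sim K^{-1}$, except that $\psi_N$ is supported in $|z|\les N^{-1}$. Insert this partition for each pair of vertices, and fix one non-zero product $\prod_{i<j}\psi_{K_{ij}}(z_i-z_j)$. We regard each pair $\{i,j\}$ as a \emph{position line} with label $K_{ij}$.

A pair $\dd=\{a,b\}$ of charged vertices in the same family is \emph{tight} if
\[
K_\dd:=\min(K_{ab},L_a,L_b)\ge Q\max_{j\notin\dd}\max(K_{aj},K_{bj}).
\]
Tight pairs are disjoint, and $K_{aj}\sim K_{bj}$ for $j\notin\dd$. A \emph{dipole} is a tight pair with $q_a=-q_b$. We fix the set of dipoles and the charges of all other charged vertices. It remains to sum over the \emph{orientation} $q_a=\pm1$ of each dipole. A \emph{unit} is a dipole, or a charged vertex that is in no dipole.

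\step{Step 2: Expansion.}
For $\theta\in\{0,1\}^{\V_c}$, we have
\[
\E\prod_i\Theta^{q_i}_{m_i^{\theta_i}}(z_i)=\exp\Big(-\sum_{i<j}\sum_Kq_iq_j\Gamma_K^{ij}\Big),
\]
where $\Gamma_K^{ij}=\Gamma_K(z_i,z_j)$ is as in Lemma \ref{LEM:cov}, with cutoffs $m_i^{\theta_i}$ and $m_j^{\theta_j}$. Call a pair of charged vertices \emph{regular} if it is a dipole or if neither vertex is in a dipole. For each regular pair we keep the factor
\begin{equation}\label{kept}
\exp\Big(-q_iq_j\sum_{K\le QK_{ij}}\Gamma^{ij}_K\Big).
\end{equation}
What is left is $e^{-Z}$, where
\begin{equation}\label{Z}
Z=\sum_{\{i,j\}\text{ regular}}\ \sum_{K>QK_{ij}}\Big[q_iq_j\Gamma_K^{ij}\Big]
+\sum_{\{\mathfrak u,\mathfrak u'\}}\sum_K\Big[\sum_{i\in\mathfrak u,\,j\in\mathfrak u'}q_iq_j\Gamma_K^{ij}\Big].
\end{equation}
The second sum is over pairs of distinct units, at least one of which is a dipole.

We claim that $|Z|\les Q^{-1/24}$. In the first sum, the terms with $K_{ij}=N$ vanish, and the others are bounded by Lemma \ref{LEM:cov}. In the second sum, consider $\Gamma_K^{aj}-\Gamma_K^{bj}$ for a dipole $\{a,b\}$. For $K>Q^{1/2}K_{aj}$, we use Lemma \ref{LEM:cov} again. For $K\le Q^{1/2}K_{aj}$, the cutoffs at $a$ and $b$ both equal $1$ on the support of $\varphi_K$, so the difference is $O(K/K_{ab})$. These terms sum to $O(Q^{-1/2})$, which proves the claim.

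We may therefore replace $e^{-Z}$ by a Taylor polynomial whose degree depends only on $\kk'$ and $|\V|$. Indeed, the factors \eqref{kept} are $O(N^3)$. Also, a product of kernels $S$ along a cycle vanishes, so $\prod|S_i|$ has a bounded integral by \eqref{S}. The error is thus an arbitrarily large negative power of $N$.

Expand the Taylor polynomial into products of the brackets in \eqref{Z}. We call each such bracket a \emph{Gaussian line} with label $K$. Next, expand the factors $S_i$ of the third type, but keep together the two terms
\[
q_a\big(S(z_a-z_i)-S(z_b-z_i)\big)
\]
for each dipole $\{a,b\}$ not containing $i$. Decompose all kernels by $S=\sum_K\Pi_KS$. Each vertex $i$ with $S_i\ne1$ now has one \emph{edge}, with a label $K$, starting at $i$ and ending at a vertex or a dipole.

An edge or Gaussian line may meet a dipole $\dd=\{a,b\}$ through a difference of its values at $z_a$ and $z_b$. If its label is at least $K_\dd$, we split the difference into its two terms. Otherwise we call the line \emph{unsplit at $\dd$} and regard it as attached to $a$. A \emph{term} is the result of all these choices. The choices involve neither $\theta$ nor the orientations.

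\step{Step 3: Cancellations.}
A term depends on $\theta_i$ only through frequencies $|\zeta|>L_i$. These occur only if $2QK_{ij}>L_i$ for some $j$, or if a Gaussian line with $2K>L_i$ is attached to $i$. Note that an unsplit line has $2K\le K_\dd$. Since the sum over $\theta_i$ is alternating, we may assume that
\begin{equation}\label{attached}
\text{each charged vertex $i$ lies on a line with label at least $L_i/Q$.}
\end{equation}
We now fix $\theta$.

For a dipole $\dd=\{a,b\}$, let $n_\dd$ be the number of edges ending in $\dd$, including any edge between $a$ and $b$, plus the number of Gaussian lines joining $\dd$ to another unit. Each of these changes sign with the orientation of $\dd$. The other lines and the factors \eqref{kept} do not change. Since $h_a^\pm=h_b^\pm=:h^\pm$, the sum over the orientation produces the coefficient
\begin{equation}\label{flip}
h^+(z_a)h^-(z_b)+(-1)^{n_\dd}h^-(z_a)h^+(z_b).
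\end{equation}
After this summation we may set $q_a=1$ in the other factors.

\step{Step 4: Majorants.}
Fix all the times. By \eqref{S} and \eqref{Gamma}, an edge with label $K$ between two vertices is $\preceq Kp_K$, and a Gaussian line is $\preceq p_K$. Also $\psi_{K_{ij}}\preceq p_{K_{ij}}$. For a regular pair, the spatial derivatives of order $k\ge1$ of the exponent in \eqref{kept} are $O((QK_{ij})^k)$. By Lemma \ref{LEM:cov}, the product of $\psi_{K_{ij}}$ and \eqref{kept} is therefore
\[
\preceq Q^3e^{-q_iq_jc_{ij}}p_{K_{ij}},\qquad c_{ij}=2\al(t_i)\log_+\frac{\min(K_{ij},L_i,L_j)}M .
\]

Consider a dipole $\dd=\{a,b\}$ and set $y=x_b-x_a$. We can freely insert copies of a bump $\wt\psi(y)$ of width $O(K_{ab}^{-1})$ that equals $1$ on the support of $\psi_{K_{ab}}$. For $|\zeta|\le K_{ab}$, we have $(1-e^{\ii\zeta\cdot y})\wt\psi\preceq|\zeta|K_{ab}^{-1}p_{K_{ab}}$. The $W$-norm of this function is $O(|\zeta|/K_{ab})$ for all $\zeta$. For a symbol $\mathsf a(t,\zeta)$, write
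\[
\mathsf a(t_a,\zeta)-\mathsf a(t_b,\zeta)e^{\ii\zeta\cdot y}=\big(\mathsf a(t_a,\zeta)-\mathsf a(t_b,\zeta)\big)+\mathsf a(t_b,\zeta)(1-e^{\ii\zeta\cdot y}),
\]
and recall that $|t_a-t_b|\les K_{ab}^{-1}$. By \eqref{S} and \eqref{Gamma}, a line with label $K$ that is unsplit at $\dd$ has its usual majorant multiplied by $(K/K_{ab})p_{K_{ab}}(y)$. A Gaussian line that is unsplit at both ends gains both factors, by the bound on $\dt\partial_{t'}\ft\Gamma$. In the same way, \eqref{coef} shows that the product of \eqref{flip} and $\wt\psi$ has $W$-norm $O(K_{ab}^{-1})$ when $n_\dd$ is odd.

We collect these bounds level by level. At level $K\ge2$, the \emph{clusters} are the connected components for the position lines with label at least $K$. The \emph{components} are defined in the same way, using all lines with label at least $K$. A charged vertex $i$ is \emph{active} if $M<K\le L_i$. For a cluster $\cc$, let $n_\cc$ be its number of active vertices, $q_\cc$ their total charge, and $e_\cc=n_\cc-\ind_{q_\cc\ne0}\ge0$.

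For a dipole $\{a,b\}$ and any other charged $j$, we have $c_{aj}=c_{bj}+O(1)$. Hence the non-regular pairs contribute $O(1)$ to $\sum q_iq_jc_{ij}$. Two vertices in the same cluster at level $K$ satisfy $K_{ij}\gtrsim K$ and $|\al(t_i)-\al(t_j)|\les K^{-1}$. With $t_\cc$ the time of any vertex in $\cc$, we obtain
\begin{align*}
-\sum_{\{i,j\}\text{ regular}}q_iq_jc_{ij}
&=\log2\sum_K\sum_\cc\al(t_\cc)(n_\cc-q_\cc^2)+O(1)\\
&\le\log2\sum_K\sum_\cc\al e_\cc+O(1).
\end{align*}

For a component $\pp$ at level $K$, let $o_\pp$ be the number of its vertices at which no edge with label at least $K$ starts. The product of the labels of all edges is then $\prod_K\prod_\pp2^{|\pp|-o_\pp}$. Set $\epsilon_\pp=1$ if $\pp$ contains a dipole $\dd$ with $K_\dd\ge K$ such that either $n_\dd$ is odd or some line with label less than $K$ is unsplit at $\dd$. Otherwise set $\epsilon_\pp=0$. The gains at the dipoles give a factor at most $\prod_K\prod_\pp2^{-\epsilon_\pp}$.

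Apply Lemma \ref{LEM:graph}(i) to the graph of all lines, and Lemma \ref{LEM:graph}(ii) to the graph of position lines. At each level, they give the factors $2^{-2(|\pp|-1)}$ and $2^{-(|\cc|-1)}$. The term is thus bounded by a constant times
\begin{equation}\label{term}
\Ld^2Q^C\prod_{K\ge2}\prod_\pp2^{-\omega_\pp},\qquad
\omega_\pp=\sum_{\cc\subset\pp}d_\cc-2+o_\pp+\epsilon_\pp,\qquad d_\cc=2|\cc|-1-\al e_\cc .
\end{equation}

\step{Step 5: Power counting.}
We claim that a non-zero term satisfies
\begin{equation}\label{omega}
\omega_\pp\ge0\quad\text{if }|\pp|=1,\qquad
\omega_\pp\ge\max\big(2\dl,\tfrac23\dl|\pp|\big)\quad\text{if }|\pp|\ge2,
\end{equation}
except at no more than $C\log Q$ levels, where \eqref{omega} may fail by at most $1$.

Choose times at which the term does not vanish identically, and let $i_*$ be a latest vertex of $\pp$. Since $\Pi_{K'}S(t)=0$ for $t\le0$, the edge of $i_*$ cannot end at a vertex of $\pp$ or at a dipole contained in $\pp$. An edge with label at least $K$ would do so, because $K_{ab}>K$ if it is unsplit at $\{a,b\}$. Hence $o_\pp\ge1$.

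Call a cluster a \emph{neutral pair} if it consists of two active vertices of opposite charges. Then
\[
d_\cc=1\ \text{ if }|\cc|=1,\qquad d_\cc=2\dl\ \text{ for a neutral pair},\qquad d_\cc\ge1+\dl|\cc|\ \text{ otherwise}.
\]
To see the last bound, note that $e_\cc\le|\cc|-1$ gives $d_\cc\ge1+\frac12(|\cc|-1)\ge1+\frac14|\cc|$. If instead $e_\cc=|\cc|$, then $|\cc|\ge4$ and $d_\cc=\frac12|\cc|-1+\dl|\cc|$.

Let $k$ be the number of clusters in $\pp$ that are not neutral pairs, and $k_1\le k$ the number of singletons. We have
\[
\omega_\pp\ge k-2+o_\pp+\epsilon_\pp+\dl(|\pp|-k_1).
\]
If $k\ge2$, this is at least $\dl|\pp|$. If $k=1$, it is at least $\dl(|\pp|-k_1)$, and $|\pp|$ is odd when $k_1=1$. In both cases \eqref{omega} follows. It also follows if $k=0$ and $o_\pp+\epsilon_\pp\ge2$.

There remains the case $k=0$, $o_\pp=1$, $\epsilon_\pp=0$, where \eqref{omega} fails by at most $1$. Here all vertices of $\pp$ are charged, and each vertex other than $i_*$ has an edge leading to a strictly later vertex of $\pp$. These edges come from factors of the third type, so $\pp$ lies in one family. A pair $\dd=\{a,b\}$ in one family that is not tight can be a neutral pair only if
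\[
K_\dd/Q<\max_{j\notin\dd}\max(K_{aj},K_{bj})<K\le K_\dd .
\]
These are the exceptional levels. At any other level, $\pp$ is a union of dipoles with $K_\dd\ge K$.

Since $\epsilon_\pp=0$, every edge entering one of these dipoles from outside it has label at least $K$. So does every Gaussian line joining it to another unit. All these lines therefore lie within $\pp$. It follows that exactly $|\pp|-1$ edges end in $\pp$, and that each of these Gaussian lines is counted twice in $\sum_{\dd\subset\pp}n_\dd$. As $|\pp|$ is even, this sum is odd. Hence some $n_\dd$ is odd, which contradicts $\epsilon_\pp=0$. This proves \eqref{omega}.

Let $K_{\max}$ be the largest label in the term, so that $K_{\max}\ge K_*/Q$. By \eqref{attached} and \eqref{omega}, outside the exceptional levels,
\[
\sum_\pp\omega_\pp\ge\tfrac23\dl\,\#\{i:K\le L_i/Q\}
\qquad\text{and}\qquad
\sum_\pp\omega_\pp\ge2\dl\,\ind_{K\le K_{\max}} .
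\]
Use the first bound for $K\le R$ and the second for $K>R$. Then \eqref{term} is at most
\[
\Ld^2Q^C\min(1,R/K_{\max})^{2\dl}\prod_i\min(L_i,R)^{-2\dl/3}.
\]
The number of sectors and terms with a given $K_{\max}$ is bounded by a fixed polynomial in $\log K_{\max}$. Summing over $K_{\max}\ge K_*/Q$ gives \eqref{diag}, provided that $\kk'$ is small.
\end{proof}

\section{Proofs of the main results}

\subsection{Derivatives of the solution map}

Let $F(z,y)=b_+(z)e^{\ii y}+b_-(z)e^{-\ii y}$, where $b_\pm$ are bounded and complex-valued. By Gronwall's inequality, the equation $v=\I[F(v)]$ has at most one bounded solution, which we denote by $v[F]$. When it exists, set
\[
V=\partial_yF(v[F]),\qquad G[F]=(1-\I V)^{-1}\I .
\]
For every bounded $V$, the operator $1-\I V$ is inverted by its Volterra series. In particular, $G[F]$ is retarded and propagates at speed at most one. By the implicit function theorem, $v[F]$ exists for an open set of $F$, on which $v[F]$ and $G[F]$ are holomorphic.

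An \emph{increment of scale $L$} is a difference $f_m-f_L$, where $m$ is a cutoff of scale $L$.

\begin{lemma}\label{LEM:der}
There is an absolute constant $C_*\ge40$ with the following property. Let $F$ be $\F_M$-measurable, and let $E\in\F_M$ be an event on which $v[F]$ exists and
\[
\|v[F]\|\le1,\qquad\|G[F]\|\le M^{40},\qquad\|b_\pm\|_{L^\infty_tC^7_x}+\|\Phi_M\|_{C^1_tC^7_x}\les M^{70}.
\]
Let $w$ be the $n$th derivative of $v[\,\cdot\,]$ at $F$, $n\ge1$, in the directions of increments of scales $L_1,\dots,L_n\in[M,N]$. Then, for even $p\ge2$ and $\kk>0$,
\begin{equation}\label{der1}
\sup_t\|\ind_Ew(t)\|_{L^p(\Omega\times\T^2_\Ld)}\les_{n,p,\kk}\Ld^{4/p}N^\kk M^{C_*n}\prod_iL_i^{-2\dl/3}.
\end{equation}
The same bound holds for the derivative of $G[\,\cdot\,]\mathsf s$, if $\mathsf s$ is deterministic and $\|\mathsf s\|_{L^\infty_tC^2_x}\le1$. Moreover, for $K\le N$ and $R\le K_*=\max(K,L_1,\dots,L_n)$,
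\begin{equation}\label{der2}
\sup_t\|\ind_E\Pi_Kw(t)\|_{L^2(\Omega\times\T^2_\Ld)}\les_{n,\kk,\Ld}N^\kk M^{C_*n}\Big(\frac R{K_*}\Big)^\dl\prod_i\min(L_i,R)^{-2\dl/3}.
\end{equation}
\end{lemma}

\begin{proof}
We condition on $\F_M$ and work on $E$. In this proof, $C$ denotes absolute exponents. Since $\I$ gains half a derivative, iterating $v=\I[F(v)]$ gives $\|v\|_{L^\infty_tC^7_x}+\|V\|_{L^\infty_tC^7_x}\les M^C$ for $v=v[F]$. The wave equation then gives $\|\dt v\|_{L^\infty_tC^5_x}\les M^C$.

For $G=G[F]$, the resolvent identity yields
\begin{equation}\label{GH}
G=\sum_{k=0}^{25}(\I V)^k\I+\I H\I,\qquad H=V(\I V)^{12}G(V\I)^{12}V .
\end{equation}
The kernel $H(z,z')$ and its derivatives of order at most three in each of $x$ and $x'$ are $O(M^C)$. Indeed, the $x'$-derivatives of $S(\cdot-z')V(z')$ of order at most three are $O(M^C)$ in $L^\infty_t\mathcal C^{-5}$. The next eleven factors $\I$ map them into $L^\infty$, where $G$ is bounded. The twelve factors after $G$ provide the derivatives in $x$.

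Repeated differentiation of the equation expresses $w(z_0)$ as a sum over rooted trees, in which every edge carries $G$ and the root has one child. There are $n$ labelled charged vertices, one for each increment. If $i$ has $k\ge0$ children, it carries the $k$th $y$-derivative of its increment at $y=v$, namely
\[
\sum_{q=\pm1}(\ii q)^kh^q\big(\Theta^q_{m_i^1}-\Theta^q_{m_i^0}\big),\qquad
h^q=-\frac{gq}{2\ii}\,e^{\frac12\E[\Phi_M^2]}e^{\ii q(\Phi_M+\phi+v)} .
\]
Every other non-root vertex has $k\ge2$ children and carries $\partial_y^kF(v)$. Each such tree occurs exactly once. The derivative of $G[\,\cdot\,]\mathsf s$ has the same description, with one additional leaf that carries $\mathsf s$.

Insert \eqref{GH} on each edge. We regard the factors $V$, the two arguments of $H$, and all other uncharged vertices as smooth vertices. There are at most $Cn$ of them. The leaves are labelled, so the trees have no automorphisms. We may thus label the remaining smooth vertices in all possible ways and divide by the number of labellings.

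Now fix the kind of each smooth vertex and its set of children. The non-root vertices still without a parent are to be attached to charged vertices. Every way of doing so that creates no cycle occurs in the sum, and attaching $i$ to $j$ gives the factor $\ii q_jS(z_j-z_i)$. The choices that create a cycle contribute zero, because $S$ and $H$ are retarded. We may therefore include them, and the sum over the choices becomes a product of factors of the third type in \eqref{types}. The kernels $H$ and the coefficients at the smooth vertices form the function $\mathsf A$.

To bound the $p$th moment, localize $x_0$ by a partition of unity with $O(\Ld^2)$ elements of unit size. By finite speed of propagation, we may insert the same spatial cutoff, of radius $O(1)$, at every other vertex. The conjugate $\overline w$ has the same form as $w$, with $\overline{h^{-q}}$ in place of $h^q$. Hence the conditional expectation of each localized integral of $|w|^p$ is a finite linear combination of diagrams with $p$ families and a common root. Normalizing the coefficients as in \eqref{coef} costs $M^{Cnp}$. Proposition \ref{PROP:diag} with $R=K_*$ gives \eqref{der1}. For \eqref{der2}, take $p=2$, omit the localization, and apply $\Pi_K$ to the two edges at the root.
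\end{proof}

\subsection{Well-posedness below the critical time}\label{SUBSEC:wp}

Fix an integer $J$ with $2C_*/J\le\dl/12$. Given a large dyadic $M_0$, set
\[
M_j=M_0^{2^j},\qquad\varrho_k=M_{kJ}^{\dl/10},\qquad r_k=\tfrac12+\sum_{0\le l<k}\varrho_l^{-1}\le1 .
\]
We assume that
\begin{equation}\label{small}
|g|T_0^2\le M_J^{-2},\qquad\Ld\le M_J^2 .
\end{equation}
Let $\ff_L=f_{2L}-f_L$. For $k\ge0$ and $kJ<j\le(k+1)J$, consider the polydisc of nonlinearities
\[
\mathcal P_j=\Big\{f_{M_{kJ}}+\sum_{M_{kJ}\le L<M_j}\ld_L\ff_L:\ \ld_L\in\mathbb C,\ |\ld_L|\le L^{\dl/3}\Big\}.
\]
It contains $f_{M_{kJ}}$ and $f_{M_j}$. Let $E_j\in\F_{M_j}$ be the event on which
\begin{gather}
\|\Phi_L\|_{C^1_tC^7_x}\le L^9\quad\text{for }M_0\le L\le M_j,\label{E1}\\
v[F]\text{ exists},\quad\|v[F]\|\le r_k,\quad\|G[F]\|\le M_j^{40}\quad\text{for all }F\in\mathcal P_j.\label{E2}
\end{gather}
For each fixed $(\ld_L)$, Lemma \ref{LEM:der} applies on $E_j$ with $M=M_j$. Set $\mathcal E_k=\bigcap_{j\le(k+1)J}E_j$.

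In the rest of the paper, we write
\[
\uM=M_{kJ},\qquad M=M_{(k+1)J},\qquad\varrho=\varrho_k .
\]
An event is \emph{negligible} if its probability is $O(M^{-A})$ for every $A$, uniformly in $k$ and $M_0$. Since $\Ld\le M^2$, fixed powers of $\Ld$ do not affect this notion.

\begin{proposition}\label{PROP:step}
Fix $B\ge1$ and let $M\le N\le M^B$. We allow $\ff_N$ to be any one increment of scale $N$. On $\mathcal E_k$, outside a negligible event, $v[F]$ exists for all
\[
F=f_M+\sum_{M\le L\le N}\ld_L\ff_L,\qquad|\ld_L|\le L^{\dl/3},
\]
and satisfies
\begin{equation}\label{step1}
\|v[F]-v[f_{\uM}]\|\le\varrho^{-1},\qquad\|G[F]\|\le N^{40},\qquad\Big\|v[F]-\sum_{n=0}^Dw_n\Big\|\le N^{-1}.
\end{equation}
Here $D=D(B,\dl)$, and the $w_n$ are the Taylor coefficients at $\mu=0$ of $v[F_\mu]$, where $F_\mu=f_{\uM}+\mu(F-f_{\uM})$.
\end{proposition}

\begin{proof}
We may assume that $M$ is large. Choose $D=D(B,\dl)$ with $\varrho^D\ge N^{150}$.

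\step{Step 1: The geometric mean.}
Let $\LL=(L_1,\dots,L_n)$, with $n\le D$ and $\uM\le L_i\le N$. Denote by $w_\LL$ and $G_\LL$ the derivatives of $v[\,\cdot\,]$ and $G[\,\cdot\,]$ at $f_{\uM}$ in the directions $\ff_{L_1},\dots,\ff_{L_n}$.

Fix $j$ with $kJ<j\le(k+1)J$. At each point of $\mathcal P_j$, we estimate the derivative in the directions with $L_i\ge M_j$ by Lemma \ref{LEM:der}, or by \eqref{E2} if there are no such directions. We obtain the remaining derivatives from Cauchy's formula on $\mathcal P_j$. Since $\mathcal E_k\subset E_j$, Minkowski's inequality gives
\[
\|\ind_{\mathcal E_k}w_\LL(t)\|_{L^p(\Omega\times\T^2_\Ld)}\les\Ld^{4/p}N^\kk\prod_{L_i<M_j}L_i^{-\dl/3}\prod_{L_i\ge M_j}M_j^{C_*}L_i^{-2\dl/3}.
\]
The left-hand side does not depend on $j$, so we may take the geometric mean of these $J$ bounds. Since $M_{j+1}=M_j^2$, the product of those $M_j$ in our range that do not exceed $L_i$ is at most $\min(L_i,M)^2$. By the choice of $J$,
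\begin{equation}\label{mean}
\|\ind_{\mathcal E_k}w_\LL(t)\|_{L^p(\Omega\times\T^2_\Ld)}\les\Ld^{4/p}N^\kk\,\mathsf b_\LL,\qquad
\mathsf b_\LL=\prod_{L_i<M}L_i^{-\dl/4}\prod_{L_i\ge M}M^{\dl/12}L_i^{-2\dl/3}.
\end{equation}
For $G_\LL\mathsf s$, the $j$th bound has an extra factor $M_j^{40}$. Hence \eqref{mean} holds for $G_\LL\mathsf s$ with an extra factor $M^{80/J}\le N$.

\step{Step 2: Uniform bounds.}
Let $\mathcal R$ be extension by zero outside $[0,T_0]$, followed by convolution with a space-time mollifier $\mathsf k$ of width $N^{-6}$. Then $\|\mathsf k\|_{C^2}\les N^{30}$, and $\|\I(1-\mathcal R)\|\les N^{-3}$ by \eqref{S}. By finite speed of propagation,
\[
\|G_\LL\mathcal R\|\les\sup_{z'}\|G_\LL\mathsf k(\cdot-z')\| .
\]
On $\mathcal E_k$, the differentiated equations and \eqref{E2} show that $w_\LL(z)$ and $(G_\LL\mathsf k(\cdot-z'))(z)$ are $\frac12$-H\"older in $z$ and $z'$, with norm at most $N^{C(D)}$. It thus suffices to take $t$ and $z'$ in nets of polynomial size. A supremum in $x$ of size at least $\mathsf b_\LL$ is attained, up to a factor $2$, on a set of measure at least $N^{-C'(D)}$. Chebyshev's inequality with $p$ large now shows that, outside a negligible event,
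\[
\|w_\LL\|\le N^{2\kk}\mathsf b_\LL,\qquad\|G_\LL\mathcal R\|\le N^{31+2\kk}\mathsf b_\LL\qquad\text{for all }\LL .
\]

Set $\ld_L=1$ for $L<M$. Then $w_n=\frac1{n!}\sum_\LL\ld_{L_1}\cdots\ld_{L_n}w_\LL$, and the same formula gives the Taylor coefficients $G_n$ of $G[F_\mu]$. We have $|\ld_{L_1}\cdots\ld_{L_n}|\,\mathsf b_\LL\le\prod L_i^{-\dl/4}$, while $\varrho^{2}=\uM^{\dl/5}$. For $\kk$ small, we obtain, for all $F$ simultaneously,
\begin{equation}\label{wn}
\|w_n\|\le\varrho^{-2n}\quad(1\le n\le D),\qquad\|G_n\mathcal R\|\le N^{32}\varrho^{-2n}\quad(0\le n\le D).
\end{equation}

\step{Step 3: Construction of the solution.}
For $|\mu|\le\varrho$, set
\[
\wt v_\mu=\sum_{n=0}^D\mu^nw_n,\qquad\wt V_\mu=\partial_yF_\mu(\wt v_\mu),\qquad\wt G_\mu=\sum_{n=0}^D\mu^nG_n\mathcal R .
\]
By \eqref{wn}, $\|\wt v_\mu\|\le2$ and $\|\wt G_\mu\|\le2N^{32}$. For $|y|\le3$, the function $F_\mu$ and its first two $y$-derivatives are $O(\varrho N^{\al+\dl/3})$, hence at most $N^2$. The two residuals
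\[
\wt v_\mu-\I[F_\mu(\wt v_\mu)],\qquad(1-\I\wt V_\mu)\wt G_\mu-\I\mathcal R
\]
are holomorphic in $\mu$, are $O(N^{34})$ on this disc, and vanish to order $D+1$ at $\mu=0$. By the Schwarz lemma, their norms at $\mu=1$ are at most $N^{-100}$. At $\mu=1$, we therefore have
\[
(1-\I\wt V)(1+\wt G\wt V)=1-\I(1-\mathcal R)\wt V+O(N^{-98})=1+O(N^{-1}),
\]
and so $\|(1-\I\wt V)^{-1}\|\les N^{34}$. The function $\wt v+e$ solves the equation if and only if
\[
e=(1-\I\wt V)^{-1}\Big(\I[F(\wt v)]-\wt v+\I\big[F(\wt v+e)-F(\wt v)-\wt Ve\big]\Big).
\]
The right-hand side is a contraction on the ball $\|e\|\le N^{-60}$. Thus $v[F]$ exists, and its potential $V$ satisfies $\|V-\wt V\|\le N^{-58}$. A Neumann series gives $\|G[F]\|\les N^{34}$. Together with \eqref{wn}, this proves \eqref{step1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(i)} and Theorem \ref{THM:damped}]
Assume \eqref{small}. By standard Gaussian estimates, the bound in \eqref{E1} fails for a given $L$ with probability $O(\Ld^2L^{-A})$ for every $A$. For $j\le J$, every $F\in\mathcal P_j$ satisfies $|F|+|\partial_yF|\les|g|M_J^{3/2}$ on $|y|\le1$. Since $\|\I\|\le T_0^2/2$, the contraction principle and \eqref{small} give \eqref{E2} when $M_0$ is large. Hence $\PP(\mathcal E_0^c)=O(M_0^{-A})$.

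For $(k+1)J<j\le(k+2)J$, apply Proposition \ref{PROP:step} with $N=M_j/2$. Since $r_{k+1}=r_k+\varrho_k^{-1}$, it shows that $\mathcal E_k\setminus\mathcal E_{k+1}$ is negligible.

Next, the cutoffs in our theorems are $m=\chi(\cdot/r)$ with $r\in\Ld^{-1}\mathbb N$. There are $O(\Ld M^{2^J})$ of them with scale $L\in[M,M^{2^J})$. Apply Proposition \ref{PROP:step} to each, with $N=L$ and $\ff_N=f_m-f_L$. On $\mathcal E_k$, outside a negligible event, we find that
\begin{equation}\label{cauchy}
\|v[f_M]-v[f_{\uM}]\|\le\varrho_k^{-1}\qquad\text{and}\qquad\|v[f_m]-v[f_{\uM}]\|\le\varrho_k^{-1}\ \text{ for all these }m .
\end{equation}
Let $\Omega_*$ be the event on which $\mathcal E_k$ and \eqref{cauchy} hold for all $k$. Then $\PP(\Omega_*^c)=O(M_0^{-A})$ for every $A$.

On $\Omega_*$, the functions $v[f_{M_{kJ}}]$ converge uniformly to a limit $v$, which does not depend on $\chi$. For the cutoffs $m$ above of scale $L\ge M_J$, we have
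\[
\|v[f_m]-v\|\les L^{-4^{-J}\dl/10},\qquad\|v[f_m]\|_{C^{1/2}_{t,x}}\les L^2 .
\]
The second bound follows from the equation. Interpolating these bounds for the differences at equal or consecutive dyadic scales, we see that $v[f_m]\to v$ in $C^s_{t,x}$ for some $s=s(\dl)>0$.

It remains to choose $M_0$. We take the largest dyadic number for which the first inequality in \eqref{small} holds. In case (a), with $T_0=T$, this gives $M_J\sim|\gamma|^{-1/2}$. In case (b), with $T_0=T$, it gives $M_J\sim|\be|^{3/2}$, so that $\Ld=\be^2\le M_J^2$ for large $|\be|$. This proves Theorem \ref{THM:main}\,(i). In case (c), we may assume $\gamma\ne0$, and then $M_J\sim T_0^{-1}$. The probability of convergence on $[0,T_0]$ therefore tends to $1$ as $T_0\to0$, which proves Theorem \ref{THM:damped}.
\end{proof}

\subsection{Loss of regularity at the critical time}\label{SUBSEC:sharp}

We now prove Theorem \ref{THM:main}\,(ii). Since $\tau\ge10\pi$, we have $\al(T)=\al$ and $\dl=\frac{12\pi-\tau}{8\pi}$. The function $\phi$ is smooth, so it suffices to show that $v(T)\notin H^\sigma$ for $\sigma>\dl$. We fix $\be$, $\gamma$, and $M_0$, allow constants to depend on them, and let $k\to\infty$. ``With high probability'' means on $\Omega_*$, outside an event of probability $o(1)$.

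Let $K=M^{B_0}$, where $B_0$ is a large fixed multiple of $5$, and let $K'=K^{6/5}$. The function $v_M=v[f_M]$ is real and $\F_M$-measurable. We compare $\Pi_Kv(T)$ with
\[
X=\Pi_K\I[f_{K'}(v_M)](T).
\]

\step{Step 1: Reduction to $X$.}
Take $N=M_{(k+k_0)J}$, with $k_0$ fixed so large that $N\ge K^2$ and $\|v-v[f_N]\|\le K^{-1}$ on $\Omega_*$. Apply Proposition \ref{PROP:step} to $F=f_M+\ld(f_N-f_M)$ with $|\ld|\le1$. With high probability, $\sum_{n\le D}w_n$ is a polynomial in $\ld$ that approximates $v[F]$ within $N^{-1}$ on this disc. By Cauchy's estimate, its coefficients of degrees $0$ and $1$ are within $N^{-1}$ of $v_M$ and
\[
w=G[f_M]\big[(f_N-f_M)(v_M)\big],
\]
respectively, and $\|w\|\le1$.

The part of higher degree is a combination of $O((\log N)^D)$ terms $w_\LL$, each with $n'\ge2$ entries $L_i\ge M$. Repeat Step 1 of the proof of Proposition \ref{PROP:step}, using \eqref{der2} with $R=M$ in place of \eqref{der1}. This gives
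\[
\|\ind_{\mathcal E_k}\Pi_Kw_\LL(T)\|_{L^2(\Omega\times\T^2_\Ld)}\les N^\kk(M/K)^\dl M^{-7\dl n'/12}\le N^\kk K^{-\dl}M^{-\dl/6}.
\]

With $V=\partial_yf_M(v_M)$, we have $v_M+w=\I[f_N(v_M)]+\I[Vw]$ and $\|\Pi_K\I[Vw]\|\les M^2K^{-1/2}$. Finally, apply Proposition \ref{PROP:diag} with two charged vertices and $R=1$, as in the proof of Lemma \ref{LEM:der}. It gives
\[
\sum_{K'\le L<N}\big\|\ind_{\mathcal E_k}\Pi_K\I[\ff_L(v_M)](T)\big\|_{L^2(\Omega\times\T^2_\Ld)}\les N^\kk M^{C_*}K^{-6\dl/5}.
\]
Choose $B_0$ large and then $\kk$ small. By Chebyshev's inequality, with high probability,
\begin{equation}\label{red}
\|\Pi_Kv(T)-X\|_{L^2}\le K^{-\dl}M^{-\dl/8}.
\end{equation}

\step{Step 2: The conditional second moment.}
Fix a small $\eta>0$ and $K_1\sim K^{1+\eta}$. Let $\wt\Gamma$ be the covariance of $\Phi_{2K_1}-\Phi_{K_1}$, and set $Y=\Phi_K+\phi+v_M$. Conditionally on $\F_K$, project $X$ onto the Wiener chaos of order $60$ generated by $\Phi_{2K_1}-\Phi_{K_1}$. We obtain
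\begin{equation}\label{low}
\E\big[\|X\|_{L^2}^2\,\big|\,\F_K\big]\gtrsim\int\varphi_K(\zeta)^2\iint H_\zeta(z)\overline{H_\zeta(z')}\,\wt\Gamma(z,z')^{60}\,dz\,dz'\,d\zeta,
\end{equation}
where
\[
H_\zeta(z)=\ft S(T-t,\zeta)\,e^{-\ii\zeta\cdot x}e^{\frac12\E[\Phi_K(z)^2]}\sin Y(z).
\]
The order is chosen so that $0\le\wt\Gamma^{60}\les\jb{K_1|z-z'|}^{-5}$, by Lemma \ref{LEM:cov}. For $t\ge T/2$, we have $\wt\Gamma(z,z)\gtrsim1$, and $\wt\Gamma$ has Lipschitz constant $O(K_1)$. Hence $\int\wt\Gamma(z,z')^{60}dz'\gtrsim K_1^{-3}$ for such $t$.

If $B_0$ is large, then $\|\nabla_{t,x}Y\|\le K^{1+\eta/2}$ with high probability. In that case $|H_\zeta|\les K^{\al-1}$ and $|\nabla_{t,x}H_\zeta|\les K^{\al+\eta/2}$ for $|\zeta|\sim K$. Replacing $H_\zeta(z')$ by $H_\zeta(z)$ in \eqref{low} thus causes an error
\begin{equation}\label{err}
O\big(K^{2\al+1+\eta/2}K_1^{-4}\big)=O\big(K^{2\al-\eta/2}K_1^{-3}\big).
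\end{equation}

After this replacement the integrand is non-negative. We restrict it to a fixed compact interval $I\subset(T/2,T)$ on which $2\al(t)\ge2\al-\eta/4$. On $I$, we have $\int\varphi_K^2\,\ft S(T-t,\zeta)^2d\zeta\gtrsim1$, since the oscillating part of $\ft S^2$ contributes $o(1)$, as in Lemma \ref{LEM:cov}. Given $\F_M$, the variable $Y(z)$ is Gaussian with variance at least $1$ for $t\in I$. Therefore $\PP(|\sin Y(z)|\le1/\log K)\les1/\log K$. By Markov's inequality, with high probability, $|\sin Y|\ge1/\log K$ on at least half of $I\times\T^2_\Ld$.

The main term is then $\gtrsim K^{2\al-\eta/4}K_1^{-3}(\log K)^{-2}$, which dominates \eqref{err}. Since $2\al-3=-2\dl$, with high probability,
\begin{equation}\label{second}
\E\big[\|X\|_{L^2}^2\,\big|\,\F_K\big]\ge K^{-2\dl-4\eta}.
\end{equation}

\step{Step 3: Concentration.}
Shift the white noise by a function of unit $L^2_{t,x}$-norm with spatial frequencies $|\zeta|>K$. By \eqref{S}, this changes $\Phi_{K'}$ by $O(K^{-1})$ in $L^2_{t,x}$. The sine is Lipschitz on $\R$, so $X$ changes in $L^2$ by
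\[
O\big(K^{-1}(K')^\al K^{-1}\big)=O(K^{-\dl-1/5}).
\]
By the Gaussian Poincar\'e inequality, the variance of $\|X\|_{L^2}$ given $\F_K$ is $O(K^{-2\dl-2/5})$. Let $\eta$ be so small that $2\eta B_0<\dl/8$. Then \eqref{second} and Chebyshev's inequality give $\|X\|_{L^2}\ge\frac12K^{-\dl-2\eta}$ with high probability. By \eqref{red},
\[
\|\Pi_Kv(T)\|_{L^2}\ge\tfrac14K^{-\dl-2\eta}
\]
with high probability. Almost surely on $\Omega_*$, this inequality therefore holds for infinitely many $K$, and $v(T)\notin H^\sigma$ for $\sigma>\dl+2\eta$. Letting $\eta\to0$ along a sequence completes the proof of Theorem \ref{THM:main}. \qed

\end{document}
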